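\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem*{cnjctr}{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Mb}{\mathbf{M}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\1}{\mathbf{1}}
\begin{document}
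\title{Approximation with prime denominators beyond $p^{-1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\alpha$ be irrational and $c<1/2$. We show that $\|\alpha p\|<p^{-1/3}\exp(-(\log p)^c)$ for infinitely many primes $p$. The best previous bound, due to Matom\"aki, was $p^{-1/3+\epsilon}$. We also show that every sufficiently large base has a palindromic prime with three digits.

Both results come from a `Type II' estimate which holds slightly past the square-root barrier for character sums. We reduce it to a bound for the norm of a sparse matrix indexed by products of small primes, and use Kloosterman sums to show that this matrix has essentially the same moments as a randomly chosen submatrix of a quasirandom one.
\end{abstract}
\maketitle

\section{Introduction}
Primes are expected to serve almost as well as arbitrary integers as denominators in Diophantine approximation. Writing $\|x\|$ for the distance from $x$ to the nearest integer, one has the following folklore analogue of Dirichlet's theorem.
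\begin{cnjctr}
Let $\alpha$ be irrational and $\theta<1$. Then there are infinitely many primes $p$ with
\begin{equation}\label{eq:Conj}
\|\alpha p\|<p^{-\theta}.
\end{equation}
\end{cnjctr}
Vinogradov \cite{Vinogradov} proved this for $\theta<1/5$. The range was extended to $\theta<1/4$ by Vaughan \cite{Vaughan}, to $3/10$ and $7/22$ by Harman \cite{HarmanI,HarmanII}, to $9/28$ by Jia \cite{Jia}, and to $16/49$ by Heath-Brown and Jia \cite{HBJia}. The record is due to Matom\"aki \cite{Matomaki}, who obtained every $\theta<1/3$.

The exponent $1/3$ is a natural barrier. If \eqref{eq:Conj} is detected by Dirichlet characters, then square-root cancellation in every character sum gives $\theta<1/3$ and just fails at $\theta=1/3$. In particular, a direct appeal to the Generalized Riemann Hypothesis does not reach $p^{-1/3}$. The barrier has been passed for other sets of denominators: Irving \cite{Irving} obtained $\theta<8/23$ for products of two primes, and Nath and Rahaman \cite{NathRahaman} obtained $\theta<6/17$ for smooth numbers. In these problems one may choose the sizes of the factors, whereas to detect primes one must handle bilinear sums of many shapes. Molla \cite{Molla} has results beyond $1/3$ over function fields.

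We pass the barrier for primes.
\begin{thrm}\label{thrm:Approx}
Let $\alpha$ be irrational and $0<c<1/2$. Then there are infinitely many primes $p$ such that
\[\|\alpha p\|<p^{-1/3}\exp\bigl(-(\log p)^{c}\bigr).\]
\end{thrm}
A problem lying exactly on the same barrier is that of finding three-digit palindromic primes in a given large base $g$, since roughly $g^2$ of the integers below $g^3$ are palindromes. Irving \cite{Irving} showed that there are three-digit palindromes with exactly two prime factors.
\begin{thrm}\label{thrm:Palindrome}
For every sufficiently large integer $g$ there is a prime whose expansion in base $g$ is a palindrome with three digits.
\end{thrm}
Both theorems follow from a result on primes in two-dimensional arithmetic progressions.
\begin{thrm}\label{thrm:Main}
Let $0<c<1/2$. Let $a\le b$ be coprime positive integers, with $b$ sufficiently large in terms of $c$. Then $au+bv$ is prime for some integers
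\[1\le u,v\le b^{1/2}\exp\bigl(-(\log b)^c\bigr).\]
\end{thrm}
The saving over $p^{-1/3}$ in Theorem \ref{thrm:Approx} exceeds any power of $\log p$, but it is not a power of $p$: we do not prove \eqref{eq:Conj} for a fixed $\theta>1/3$. The restriction $c<1/2$ arises because we use a set of auxiliary primes whose product must be $b^{o(1)}$.

\section{Outline of the proof}
This section is informal and is not used later.

Let $V$ be slightly less than $b^{1/2}$ and let $X=bV$. We look for a prime of size $X$ which is congruent to $av$ modulo $q$ for some $v\le V$. Here $q=b+ja$, with $j$ small and chosen so that $q$ is not a multiple of the conductor of any badly behaved character. (A similar avoidance argument appears in \cite{AGP}.) We are free to restrict $v$ to integers with a convenient factorization. A sieve argument reduces the problem to some simple linear estimates and to the evaluation of
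\[\sum_{v}\sum_{mn\equiv av\Mod{q}}\alpha_m\beta_n,\qquad X^{1/3+\epsilon}\le n\le X^{1/2-\epsilon}.\]

We use Linnik's dispersion method. Suppose that $v=st$, and keep $s$ outside with $m$ when applying Cauchy--Schwarz. This enlarges the diagonal but makes the off-diagonal terms accessible in a wider range; compare the remarks of Maynard \cite[Section 11]{Maynard} on the corresponding trade for norm forms. Let $\mu$ and $\nu$ be the expected numbers of representations of a residue class as $m/s$ and as $n/t$. The diagonal is acceptable if $\nu>1$, and nothing is lost in extending $m/s$ to all residue classes if $\mu\ge1$. Since $\mu\nu\approx XV/q^2$, these conditions force $V>b^{1/2}$, which is the barrier.

We therefore take $v=epst$. Here $p$ is a prime of size $P=b^{o(1)}$, and $e$ lies in a set $\Ec\subseteq[1,E]$ of products of very small primes, with $E$ much smaller than $P$. Now $\mu\nu\approx1/EP$. In Cauchy--Schwarz we retain the indicator function $Y$ of the fractions $m/s$, and our task is to show that $Y$ can be replaced by its mean value. Once this is done, the remaining sum is estimated with characters, following a dichotomy of Matom\"aki and Radziwi\l\l{} \cite{MR}.

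Let $\Psi$ be $Y$ minus its mean. A change of variables expresses the error as an average over $\xi\Mod q$ of bilinear forms, with matrix
\[\sum_{\ell:\ g|\ell,\ g'|\ell}\Psi(\xi\ell pp').\]
The rows and columns are indexed by pairs $(g,p)$ and $(g',p')$, where $g,g',\ell$ are products of the small primes and $\ell/g,\ell/g'\in\Ec$. This matrix is quasirandom. However, we only see the proportion $\nu$ of its rows and columns which correspond to fractions $n/t$. Weil's bound shows that, as far as moments of fairly high order can tell, these are selected independently for different $p$. We can then use results on random submatrices.

The small primes are what make this work. A typical row of the submatrix has about $(\#\Ec)^2/E$ significant entries, which is large, whereas without the factor $e$ it would have fewer than one. On the other hand, there are so few small primes that the matrix has dimension $b^{o(1)}$, and so the available moments control its norm. The use of high moments for operators built from auxiliary primes goes back to Helfgott and Radziwi\l\l{} \cite{HR}, and padding by products of such primes is used for shifted primes in \cite{OpenAI}. We do not need any results from these papers.

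\section{Notation}
We fix $0<c<1/2$, and fix $0<\gamma<1$ with $c(2+2\gamma)<1$. Asymptotic notation refers to $b\to\infty$ and is uniform in $a$. We put
\begin{gather*}
L=\log b,\qquad \omega=\lceil L^c\rceil,\qquad R=\omega^{2+\gamma},\\
K=e^{\omega},\qquad E=(2R)^\omega,\qquad P=\exp(\omega^{1+\gamma}).
\end{gather*}
Thus $K=E^{o(1)}$, $E=P^{o(1)}$ and $P=b^{o(1)}$. We write $x\lesssim y$ if $x\ll K^{O(1)}y$, and $x\approx y$ if $x\lesssim y\lesssim x$.

The letters $\eta,\epsilon$ denote fixed constants in $(0,1/200)$. Implied constants may depend on $c,\gamma,\eta,\epsilon$, except in the proof in Section \ref{sec:Sieve}, where dependence on $\eta,\epsilon$ is displayed.

We write $\Ex$ for the average over a finite set, $\Gc=(\Zz/q\Zz)^\times$, and $\bar\xi$ for the inverse of $\xi\in\Gc$. Sums and averages over $\xi$ are over $\Gc$, and $\hat F(\chi)=\Ex_\xi F(\xi)\bar\chi(\xi)$. The norm of a matrix is its operator norm. Integrals without limits are over $\Rr/\Zz$, and $e(x)=e^{2\pi ix}$.

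We fix a non-zero smooth function $\Phi\ge0$ supported in $(1,2)$. We also fix a Schwartz function $\Phi_1\ge0$ with $\Phi_1\ge1$ on $[-2,2]$ and with Fourier transform supported in $[-1,1]$.

\section{Basic Estimates}
\begin{lmm}[Lattice points and lines]\label{lmm:Lines}
Let $\Lambda\subseteq\Rr^2$ be a lattice and $\mathcal{C}$ a convex body symmetric about $0$. Then $\Lambda\cap\mathcal{C}$ is covered by $O(1+\vol(\mathcal{C})/\det\Lambda)$ lines through $0$.
\end{lmm}
\begin{proof}
If one line does not suffice then both successive minima $\lambda_1,\lambda_2$ are at most $1$. In this case the number of points is $O(1/\lambda_1\lambda_2)=O(\vol(\mathcal{C})/\det\Lambda)$, by Minkowski's second theorem.
\end{proof}

\begin{lmm}[Large values]\label{lmm:LargeValues}
Let $b\le q\le b^2$ and let $\delta>0$ be fixed.
\begin{enumerate}
\item[(i)] Let $K\le T\le q^{o(1)}$, and let $\mathcal{W}$ be a set of at least $T/L^2$ primes in $(T,2T]$ not dividing $q$. Then at most $q^{3\delta}$ characters $\chi\Mod q$ satisfy $|\Ex_{p\in\mathcal{W}}\chi(p)|>T^{-\delta}$.
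\item[(ii)] If $\Xc$ is a set of characters modulo $q$, $N\ge1$ and $|\beta_n|\le1$, then
\[\sum_{\chi\in\Xc}\Bigl|\sum_{N<n\le2N}\beta_n\chi(n)\Bigr|^2\ll N^2+Nq^{1/2}L\,\#\Xc.\]
\end{enumerate}
\end{lmm}
\begin{proof}
Let $j=\lfloor\log q/\log 2T\rfloor$. By orthogonality $\sum_\chi|\Ex_p\chi(p)|^{2j}\le q\,j!/(\#\mathcal{W})^j$. Since $q\le(2T)^{j+1}$, the number of characters in (i) is at most $2T(2L^3)^jT^{2\delta j}\le q^{2\delta+o(1)}$. Part (ii) is the Hal\'asz--Montgomery inequality, which follows from duality and the P\'olya--Vinogradov inequality.
\end{proof}

The next lemma is the `P\'olya--Vinogradov' bound for bilinear forms in Kloosterman sums (see \cite{FKM} for prime moduli). We give a proof since our modulus is arbitrary.
\begin{lmm}[Bilinear Kloosterman sums]\label{lmm:Kloosterman}
Let $f_1,f_2$ be trigonometric polynomials of degrees at most $H_1,H_2\ge1$, with $H_1<q/2$ and $\int f_1=0$. Then for any $a'\in\Gc$,
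\[\Bigl|\sum_{\xi}f_1\Bigl(\frac{\xi}{q}\Bigr)f_2\Bigl(\frac{a'\bar\xi}{q}\Bigr)\Bigr|\le q^{o(1)}\|f_1\|_2\|f_2\|_2\bigl(H_1q^{3/2}+H_2q\bigr)^{1/2}.\]
\end{lmm}
\begin{proof}
We may assume $\|f_1\|_2=\|f_2\|_2=1$. Expand $f_2$, apply Cauchy--Schwarz over its frequencies $h$, insert the weight $\Phi_1(h/H_2)$ and use Poisson summation. The square of the left hand side is then
\[\ll H_2\sum_{|w|\le\min(q/H_2,q/2)}|C(w)|,\qquad C(w)=\sum_{\substack{\xi,\xi'\in\Gc\\ a'(\bar\xi'-\bar\xi)=w}}f_1(\xi/q)\overline{f_1(\xi'/q)}.\]
By Parseval's identity $C(0)\le q$.

Let $w\ne0$ and $g=\gcd(w,q)$, and write $\overline{a'}w\equiv gw_1\Mod q$ with $\gcd(w_1,q)=1$. As $\xi$ runs over the residues modulo $q$, the quantity $x=1+gw_1\xi$ runs over the residues modulo $gq$ with $x\equiv1\Mod g$. The relation in $C(w)$ says that $x$ is a unit and $\xi'=\xi\bar x$. Hence
\[e\Bigl(\frac{h_1\xi-h_2\xi'}{q}\Bigr)=e\Bigl(\frac{\bar w_1(h_1x+h_2\bar x-h_1-h_2)}{gq}\Bigr),\]
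with inverses taken modulo $gq$. We remove the condition $\gcd(\xi,q)=1$ by M\"obius inversion. This gives conditions $x\equiv1\Mod{gd}$ with $d|q$, which we detect by additive characters. By Weil's bound, the sum of the above expression over the pairs $\xi,\xi'$ in $C(w)$ is at most $q^{o(1)}(gq)^{1/2}\gcd(h_2,gq)^{1/2}$ in absolute value. Only $h_2\ne0$ occurs, so Cauchy--Schwarz gives $|C(w)|\le q^{o(1)}H_1(gq)^{1/2}$. Summing over $w$ completes the proof.
\end{proof}

If $f$ has bounded variation on $\Rr/\Zz$, then M\"obius inversion gives
\begin{equation}\label{eq:Variation}
\sum_\xi f(\xi/q)=\phi(q)\int f+O(\tau(q)\Var f).
\end{equation}
\begin{lmm}[Independence of a residue and its inverse]\label{lmm:Mixing}
Let $f_1,f_2$ be step functions on $\Rr/\Zz$ bounded by $1$, with at most $q^{1/2-2\epsilon}$ and $q^{1-2\epsilon}$ discontinuities respectively. Then for any $a'\in\Gc$,
\[\Ex_\xi f_1(\xi/q)f_2(a'\bar\xi/q)=\int f_1\int f_2+O(q^{-\epsilon/3}).\]
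\end{lmm}
\begin{proof}
Let $f_i^*$ be the Fej\'er mean of $f_i$ of order $H_i$, where $H_1=\lceil q^{1/2-\epsilon}\rceil$ and $H_2=\lceil q^{1-\epsilon}\rceil$. At distance $t$ from the nearest discontinuity we have $f_i-f_i^*\ll\min(1,1/H_it)$. Hence $\sum_\xi|f_i-f_i^*|(\xi/q)\ll q^{1-\epsilon}\log q$, and we may replace $f_i$ by $f_i^*$. Now apply Lemma \ref{lmm:Kloosterman} to $f_1^*-\int f_1$ and $f_2^*$, and \eqref{eq:Variation} to $f_2^*$.
\end{proof}

Finally, we need a block version of a result of Rudelson and Vershynin \cite{RV}.
\begin{lmm}[Random submatrices]\label{lmm:Sampling}
Let $\Mb$ be a matrix with at most $n$ rows and $n$ columns, with entries bounded by $1$, and with all rows and columns of $\ell^1$ norm at most $\Delta$. Partition the rows into blocks, and likewise the columns. From each block select a random subset, independently for all the blocks. Assume that each row or column is selected with probability at most $\nu$, and that rows (or columns) selected from the same block always have disjoint supports. Then for $t\ge1$ the selected submatrix $\Bb$ satisfies
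\[\|\Bb\|^2\ll\nu^2\|\Mb\|^2+t\nu\Delta+t^2\]
with probability at least $1-3n2^{-t}$.
\end{lmm}
\begin{proof}
We use the matrix Chernoff bound \cite[Theorem 1.1]{Tropp} in the following form. If $X_j$ are independent positive semidefinite matrices of size at most $n$ with $\|X_j\|\le T$, then $\|\sum X_j\|\le6\|\sum\Ex X_j\|+tT$ with probability at least $1-n2^{-t}$.

Let $\Mb'$ consist of the selected columns. Then $\Mb'\Mb'^*$ is a sum of independent contributions from the blocks. Each has norm at most $\Delta$, because the columns selected from a block are orthogonal. The expectation of the sum is at most $\nu\Mb\Mb^*$. Thus, outside an event of probability $n2^{-t}$, we have $\|\Mb'\|^2\le6\nu\|\Mb\|^2+t\Delta$.

Each block contributes at most one non-zero entry to a given row of $\Mb'$. Applying the bound to the diagonal part of $\Mb'\Mb'^*$, we see that outside a second such event all rows of $\Mb'$ have squared length at most $6\nu\Delta+t$.

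Now fix such an $\Mb'$ and select the rows. The first argument shows that, outside a third such event, $\|\Bb\|^2\le6\nu\|\Mb'\|^2+t(6\nu\Delta+t)$.
\end{proof}

\section{Initial Manipulations}
We first describe the factors of $v$. Let $\Pc_0$ be the set of primes in $(R,2R]$, let $d_0=\#\Pc_0$, and let $\Pi_0$ be their product. Then $2R\le L$ and $\Pi_0=b^{o(1)}$. Let $\Ec\subseteq[1,E]$ be the set of products of $\omega$ distinct primes of $\Pc_0$. Let $\Pc$ be the set of primes in $(P,2P]$ congruent to $1\Mod4$.

Put $U=b^{1/2}/(EPK^3)$. Choose an integer $r\ll\log L$ such that $V_r=U^{1/(2^r-1)}$ lies in $[E,E^3)$, and let $V_i=V_r^{2^{r-i}}$ for $1\le i\le r$. Then
\[V_1\cdots V_r=U,\qquad V_1=b^{1/4+o(1)},\qquad V_2=b^{1/8+o(1)}.\]
Let $\Vc_i$ be the set of primes in $(V_i,2V_i]$ congruent to $3\Mod4$. The sets $\Pc_0,\Pc,\Vc_1,\dots,\Vc_r$ are disjoint.

\begin{lmm}[Choice of modulus]\label{lmm:Modulus}
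There is an integer $0\le j\le K^{1/2}$ such that $q=b+ja$ has no prime factor up to $L$, and every non-principal character $\chi\Mod q$ satisfies
\begin{equation}\label{eq:GoodChars}
\Ex_{v\in\Vc_1}\chi(v)\ll\exp(-(\log L)^2).
\end{equation}
\end{lmm}
\begin{proof}
Call a primitive character with conductor in $(1,b^2]$ bad if $|\Ex_{v\in\Vc_1}\chi(v)|>\exp(-(\log L)^2)$. Since $V_1^{20}\ge b^4$, the large sieve applied to $(\sum_{v\in\Vc_1}\chi(v))^{20}$ shows that there are $O(L^{20}\exp(40(\log L)^2))$ bad characters. Take one prime factor of each bad conductor, together with all primes up to $L$. This gives $k=K^{o(1)}$ primes. As $\gcd(a,b)=1$, each of them divides $b+ja$ for at most one residue class of $j$. By Iwaniec's bound for Jacobsthal's function \cite{Iwaniec}, some $0\le j\ll(k\log k)^2$ avoids all these classes. A non-principal character modulo $q$ is then induced by a character which is not bad, and the two agree on all but $O(1)$ elements of $\Vc_1$.
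\end{proof}

We fix this $q$, so that $q\approx b$, $\gcd(a,q)=1$ and $\phi(q)\gg q$. We delete from $\Pc$ and the $\Vc_i$ the $O(L)$ primes dividing $q$, which does not affect \eqref{eq:GoodChars}. Since $r\ll\log L$, we have $\prod_{i\in I}\#\Vc_i\approx\prod_{i\in I}2V_i$ for any $I\subseteq\{1,\dots,r\}$. Let
\[\Vc=\{epv_1\cdots v_r:\ e\in\Ec,\ p\in\Pc,\ v_i\in\Vc_i\},\qquad V=b^{1/2}K^{-2},\qquad X=bV.\]
Each element of $\Vc$ has a unique such factorization, is coprime to $q$, and is at most $V$. Define
\[A_n=\sum_{v\in\Vc}\1_{n\equiv av\Mod q},\qquad B_n=\frac{\#\Vc}{\phi(q)}\1_{\gcd(n,q)=1},\qquad w_n=A_n-B_n,\qquad\Sigma=\frac{X\#\Vc}{q}.\]
Then $0\le A_n,B_n\le1$, and
\[q=X^{2/3+o(1)},\qquad\#\Vc=X^{1/3+o(1)},\qquad\Sigma=X^{2/3+o(1)}.\]

\begin{prpstn}[Primes in the progressions $av\Mod q$]\label{prpstn:Primes}
We have
\[\sum_{n\text{ prime}}\Phi(n/X)w_n=o(\Sigma/L).\]
\end{prpstn}

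\begin{proof}[Proof of Theorem \ref{thrm:Main} assuming Proposition \ref{prpstn:Primes}]
The prime number theorem gives $\sum_{n\text{ prime}}\Phi(n/X)B_n\gg\Sigma/L$. Hence there is a prime $n\in(X,2X)$ with $n=av+qu$ for some $v\in\Vc$ and $u\in\Zz$. Since $av\le X$ and $q\ge b$, we have $1\le u\le2V$. Thus $n=a(v+ju)+bu$, and both coefficients lie between $1$ and $(2j+2)V\le b^{1/2}/K$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thrm:Approx} and \ref{thrm:Palindrome} assuming Theorem \ref{thrm:Main}]
Let $a<b$ be the denominators of consecutive convergents to $\alpha$. They are coprime, and $\|\alpha a\|,\|\alpha b\|\le1/b$. Choose $c<c'<1/2$. For large $b$, Theorem \ref{thrm:Main} gives a prime $p=au+bv$ with $b\le p\le b^{3/2}$ and
\[\|\alpha p\|\le2b^{-1/2}\exp(-(\log b)^{c'})<p^{-1/3}\exp(-(\log p)^c).\]
This proves Theorem \ref{thrm:Approx}. For Theorem \ref{thrm:Palindrome}, take $a=g$ and $b=g^2+1$. We obtain a prime $vg^2+ug+v$ with $1\le u,v<g$.
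\end{proof}
It remains to prove Proposition \ref{prpstn:Primes}.

\section{Sieve Decomposition}\label{sec:Sieve}
Call a positive integer \emph{rough} if it has no prime factor less than $X^\eta$. We require three estimates.

\begin{prpstn}[Type I estimate]\label{prpstn:TypeI}
For $C_n=A_n$ or $C_n=B_n$ we have
\[\sum_{\substack{d\le X^{2/5}\\ \gcd(d,q)=1}}\Bigl|\sum_{d|n}\Phi(n/X)C_n-\frac{\hat\Phi(0)\Sigma}{d}\Bigr|\le X^{13/20+o(1)}.\]
\end{prpstn}

\begin{prpstn}[Upper bound]\label{prpstn:Upper}
If $X^{1/3}\ll N\ll X^{1/2}$ then
\[\sum_{\substack{m,n\text{ rough}\\ N<n\le2N}}\Phi(mn/X)(A_{mn}+B_{mn})\ll_\eta\frac{\Sigma}{L^2}.\]
\end{prpstn}

\begin{prpstn}[Type II estimate]\label{prpstn:TypeII}
Let $MN\asymp X$ and $X^{1/3+\epsilon}\le N\le X^{1/2-\epsilon}$. Let $\alpha_m,\beta_n$ be bounded by $1$ and supported on rough integers in $(M,2M]$ and $(N,2N]$ respectively. Then for any fixed $A>0$,
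\[\sum_{m,n}\alpha_m\beta_nw_{mn}\ll_A\Sigma L^{-A}.\]
\end{prpstn}

\begin{proof}[Proof of Proposition \ref{prpstn:Primes} assuming Propositions \ref{prpstn:TypeI}, \ref{prpstn:Upper} and \ref{prpstn:TypeII}]
By Mellin inversion, Proposition \ref{prpstn:TypeII} also holds with an extra factor $\Phi(mn/X)$. Proper prime powers contribute $O(X^{1/2})$, so by Linnik's identity it suffices to bound
\begin{equation}\label{eq:Linnik}
\sum_{j\le2/\eta}\frac{(-1)^{j-1}}{j}\sum_{\substack{n_1,\dots,n_j>1\\ \text{rough}}}\Phi\Bigl(\frac{n_1\cdots n_j}{X}\Bigr)w_{n_1\cdots n_j}.
\end{equation}

At most one $n_i$ exceeds $X^{13/20}$. The terms in which one does sum to
\[\sum_{\substack{d,m\text{ rough}\\ m>X^{13/20}}}\mu(d)\Phi(dm/X)w_{dm},\]
where $\mu(d)$ is the M\"obius function. The part with $X^{7/20}<d\le2X^{7/20}$ is $o(\Sigma/L)$ by Proposition \ref{prpstn:TypeII}. For $d\le X^{7/20}$ the lower bound on $m$ is automatic, and we may assume $\gcd(d,q)=1$. We sift $m$ by the primes below $X^\eta$ not dividing $q$, using the fundamental lemma \cite[Lemma 6.3]{IK} with level $X^{1/20}$. The sequences $A$ and $B$ have the same main term, which is $O(\Sigma/(d\eta L))$, and the relative error is $O(e^{-1/(20\eta)})$. The remainders are negligible by Proposition \ref{prpstn:TypeI}. The sum of $1/d$ over rough $d\le X$ is $O(1/\eta)$, so these terms contribute $O(\eta^{-2}e^{-1/(20\eta)}\Sigma/L)$.

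In the other terms of \eqref{eq:Linnik} we place each $n_i$ in a dyadic range $(N_i,2N_i]$, with $N_i\le X^{13/20}$ and $\prod N_i\asymp_\eta X$. Some subproduct of the $N_i$ lies in $[X^{1/3},X^{2/3}]$: either a single $N_i$ does, or we multiply them in turn until the product reaches $X^{1/3}$. Passing to the complement if necessary, we obtain a subproduct $N$ with $X^{1/3}\ll_\eta N\ll_\eta X^{1/2}$.

A rough integer up to $2X$ has $O_\eta(1)$ factorizations, and there are $L^{O_\eta(1)}$ choices of ranges. Thus the ranges with $X^{1/3+2\epsilon}\le N\le X^{1/2-2\epsilon}$ contribute $o(\Sigma/L)$, by Proposition \ref{prpstn:TypeII}. In all remaining terms the corresponding product of the $n_i$ lies in one of $O(\epsilon L)$ dyadic intervals. By Proposition \ref{prpstn:Upper} they contribute $O_\eta(\epsilon\Sigma/L)$ in total. The result follows on taking first $\eta$ and then $\epsilon$ sufficiently small.
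\end{proof}

\section{Type I sums}
\begin{proof}[Proof of Proposition \ref{prpstn:TypeI}]
For $B_n$, M\"obius inversion shows that each summand is $O(\tau(q))$. For $A_n$, Poisson summation gives
\[\sum_{d|n}\Phi(n/X)A_n=\frac{X}{dq}\sum_{h\in\Zz}\hat\Phi\Bigl(\frac{hX}{dq}\Bigr)S(h,d),\qquad S(h,d)=\sum_{v\in\Vc}e\Bigl(\frac{hav\bar d}{q}\Bigr).\]
The term $h=0$ is the main term, and the terms with $|h|>X^{1/10}$ are negligible. It therefore suffices to show that
\begin{equation}\label{eq:TypeITarget}
\sum_{D<d\le2D}|S(h,d)|\le X^{13/20+o(1)}
\end{equation}
for $D\le X^{2/5}$ and $0<|h|\le X^{1/10}$, with $d$ coprime to $q$ throughout.

Write $v=v_1v'$ with $v'\le V'=V/V_1$. Cauchy--Schwarz over $v'$ gives
\[|S(h,d)|^2\ll V'\sum_{v_1,v_1'\in\Vc_1}\min\bigl(V',\|ka\bar d/q\|^{-1}\bigr),\qquad k=h(v_1-v_1').\]
Suppose that $k\ne0$, so that $q\nmid ka$. If $\|ka\bar d/q\|\le1/T$, then $d$ divides a non-zero integer which is congruent to $ka\Mod q$ and has size at most $2Dq/T$. By the divisor bound there are at most $X^{o(1)}(1+D/T)$ such $d$. Summing over dyadic $T\le V'$, and recalling that $V_1,V'=X^{1/6+o(1)}$, we obtain
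\[\sum_{D<d\le2D}|S(h,d)|^2\le X^{o(1)}V'\bigl(DV_1V'+V_1^2(D+V')\bigr)\le X^{9/10+o(1)}.\]
This gives \eqref{eq:TypeITarget}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Upper}]
The bound for $B_{mn}$ is immediate from a sieve upper bound. For $A_{mn}$, let $M=X/N$. Let $\lambda_d$ be upper bound sieve weights for the rough numbers, bounded by $1$ and supported on $d\le X^\eta$ coprime to $q$, with $\sum\lambda_d/d\ll1/L$. The sum in question is
\begin{equation}\label{eq:UpperSum}
\ll\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}\sum_{v\in\Vc}\sum_{\substack{m,n\in\Zz\\ d_1d_2mn\equiv av\Mod q}}\Phi_1\Bigl(\frac{d_1m}{M}\Bigr)\Phi_1\Bigl(\frac{d_2n}{N}\Bigr).
\end{equation}
Write $v=v_2v'$ with $v_2\in\Vc_2$. The sum over $v,m,n$ equals $\sum_\xi f_1(\xi/q)f_2(a\overline{d_1d_2\xi}/q)$, where
\[f_1(\theta)=\sum_{v_2}\sum_{k\in\Zz}\Phi_1\Bigl(\frac{d_1q(v_2\theta+k)}{M}\Bigr),\qquad f_2(\theta)=\sum_{v'}\sum_{k\in\Zz}\Phi_1\Bigl(\frac{d_2q(v'\theta+k)}{N}\Bigr).\]
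We have $v_2\le q^{1/8+o(1)}$ and $v'\le q^{3/8+o(1)}$. By Poisson summation, $f_1$ and $f_2$ are trigonometric polynomials of degrees at most $q^{3/8+2\eta}$ and $q^{7/8+2\eta}$. Their means $I_1,I_2$ are at most $q^{1/8+o(1)}$, and
\[I_1I_2=\frac{\hat\Phi_1(0)^2\Sigma}{d_1d_2q}\le q^{o(1)}.\]
Each non-zero frequency arises $q^{o(1)}$ times, by the divisor bound, so $\|f_i-I_i\|_2^2\le q^{o(1)}I_i$. Also $\Var f_i\le q^{3/4+o(1)}$.

We apply Lemma \ref{lmm:Kloosterman} to $f_1-I_1$ and $f_2-I_2$, and \eqref{eq:Variation} to the cross terms. This shows that the sum over $v,m,n$ is $\phi(q)I_1I_2+O(q^{15/16+\eta+o(1)})$. Therefore \eqref{eq:UpperSum} is $O(\Sigma/L^2+q^{15/16+4\eta+o(1)})$, as required.
\end{proof}
Only Proposition \ref{prpstn:TypeII} is now outstanding.

\section{Type II Estimate: Reduction to a quadratic form}
We keep the hypotheses of Proposition \ref{prpstn:TypeII}, and put $\delta=\min(\epsilon,\eta)/10$. We may assume that $\alpha_m,\beta_n$ are supported on integers coprime to $q$. We have
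\begin{equation}\label{eq:Ranges}
q^{3\epsilon/2+o(1)}\le q/M\le q^{1/4-3\epsilon/2+o(1)},\qquad q/N\le q^{1/2-3\epsilon/2+o(1)}.
\end{equation}

\subsection{Splitting the variables}
The products $\prod_{i\in I}V_i$ with $I\subseteq\{2,\dots,r-1\}$ are exactly the powers of $V_{r-1}$ less than $V_1$. Since $V_{r-1}<E^6$, by \eqref{eq:Ranges} we can choose such an $I$ with
\[E^{-12}\le\frac Mq\prod_{i\in I}V_i\le E^{-6}.\]
Let $\Sc$ be the set of products $\prod_{i\in I}v_i$, and $\Tc$ the set of products $\prod_{i\notin I}v_i$, with $v_i\in\Vc_i$. Put
\[\mu=\frac{M\#\Sc}{q}\approx\frac{M\max\Sc}{q},\qquad\nu=\frac{N\#\Tc}{q}\approx\frac{N\max\Tc}{q}.\]
Since $\mu\nu\approx XU/q^2$, we have
\begin{equation}\label{eq:Densities}
E^{-13}\le\mu\le E^{-5},\qquad\mu\nu P\approx\frac1E,\qquad\nu P\gtrsim E^4,\qquad\nu\le P^{-1/2}.
\end{equation}
Let $D=\Pi_0^2$ and $a'=a\bar D^2\in\Gc$. For $\xi\in\Gc$ define
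\[F(\xi)=\sum_{\substack{s\in\Sc,\ \gcd(m,s)=1\\ m\equiv D\xi s\Mod q}}\alpha_m,\qquad H(\xi)=\sum_{\substack{t\in\Tc,\ \gcd(n,t)=1\\ n\equiv Da'\bar\xi t\Mod q}}\beta_n,\qquad H_0=\Ex_\xi H(\xi).\]

The coprimality conditions are harmless. If one fails, then $mn$ is divisible by a prime $v_i\ge X^\eta$. For each $v\in\Vc$ there are $O(X^{1-\eta}/q)$ such integers $mn\equiv av\Mod q$, each with $O(1)$ factorizations. Similarly, for given rough $m$ or $n$, the condition removes a proportion $O(LX^{-\eta})$ of $\Sc$ or $\Tc$. Hence
\begin{equation}\label{eq:TypeIIForm}
\sum_{m,n}\alpha_m\beta_nw_{mn}=\phi(q)\#\Ec\#\Pc\,\Ex_\xi F(\xi)\Bigl(\Ex_{e\in\Ec}\Ex_{p\in\Pc}H(\xi\overline{ep})-H_0\Bigr)+O(\Sigma X^{-\eta/2}).
\end{equation}
As $q\#\Ec\#\Pc\mu\nu\asymp\Sigma$, we must show that the average over $\xi$ is $O(\mu\nu L^{-A})$. From now on $p$ denotes an element of $\Pc$.

\subsection{Majorants}
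Let $y_0$ be the indicator function of the set of $\theta\in\Rr/\Zz$ such that $s\theta\in(M/q,2M/q]\Mod1$ for some $s\in\Sc$. Define $z_0$ in the same way using $N$ and $\Tc$. Let $\Rc$ be the set of rationals $e_1e_2/e_3e_4\ne1$ with $e_i\in\Ec$. Then $D\rho$ is an integer for $\rho\in\Rc$, and we may define
\[y(\theta)=y_0(D\theta)\prod_{\rho\in\Rc}\bigl(1-y_0(D\rho\theta)\bigr),\qquad z(\theta)=z_0(D\theta)\prod_{\rho\in\Rc}\bigl(1-z_0(D\rho\theta)\bigr).\]
We have $\int y\le\mu$ and $\int z\le\nu$. By construction, if $g,g'$ are positive integers with $g'/g\in\Rc$ then
\begin{equation}\label{eq:Separation}
y(g\theta)y(g'\theta)=z(g\theta)z(g'\theta)=0\qquad\text{for all }\theta.
\end{equation}
The function $y_0$ has at most $2(\max\Sc)^2\le2(q/M)^2$ discontinuities, and similarly for $z_0$. Thus, by \eqref{eq:Ranges}, $y$ has at most $q^{1/2-3\epsilon+o(1)}$ discontinuities and $z$ has at most $q^{1-3\epsilon+o(1)}$. Put
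\begin{gather*}
Y(\xi)=y(\xi/q),\qquad Z(\xi)=z(a'\bar\xi/q),\qquad\mu_0=\Ex_\xi Y(\xi),\\
\psi=y-\mu_0,\qquad\Psi=Y-\mu_0.
\end{gather*}
Counting pairs $(m,s)$ and $(n,t)$ shows that $\mu_0\ll\mu$ and $\Ex_\xi Z(\xi)\ll\nu$.

\begin{lmm}\label{lmm:Majorant}
We have $|F|\le Y$ and $|H|\le Z$.
\end{lmm}
\begin{proof}
Let $(m,s)$ occur in $F(\xi)$ with $\alpha_m\ne0$, so that $y_0(D\xi/q)=1$. Let $\rho\in\Rc\cup\{1\}$, and write $\rho=\rho_1/\rho_2$ in lowest terms. Suppose that $m'\equiv D\rho\xi s'\Mod q$ with $m'\in(M,2M]$ and $s'\in\Sc$. Then $m'\rho_2s\equiv m\rho_1s'\Mod q$. Both sides are less than $q$ by \eqref{eq:Densities}, so $m'/s'=m\rho_1/s\rho_2$.

The last fraction is in lowest terms, since $m$ and $s$ are coprime and have no prime factor in $\Pc_0$. Thus $s\rho_2|s'$, which forces $s'=s$ and $\rho_2=1$. Then $m'=m\rho_1$, and so $\rho_1=1$ and $m'=m$. Hence $Y(\xi)=1$, and $F(\xi)$ has only one non-zero term. The proof for $H$ is the same.
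\end{proof}

\begin{lmm}[Transference]\label{lmm:Transfer}
Let $f$ be a step function bounded by $1$ with at most $q^{1/2-2\epsilon}$ discontinuities. Let $W\le q^{\epsilon/2}$ be coprime to $q$, and let $g_1,\dots,g_j$ be positive divisors of $W$, where $0\le j\le L$. Then
\[\Ex_\xi f(\xi/q)\prod_{i=1}^jZ(\xi g_i)=\int f\cdot\int\prod_{i=1}^jz(W\theta/g_i)\,d\theta+O(q^{-\epsilon/3}).\]
The last integral is unchanged if $W$ is replaced by any multiple of $W$.
\end{lmm}
\begin{proof}
Apply Lemma \ref{lmm:Mixing} with $f_2(\theta)=\prod_iz(W\theta/g_i)$ and with $a'\bar W$ in place of $a'$. The final claim holds because multiplication by a positive integer preserves Lebesgue measure on $\Rr/\Zz$.
\end{proof}
The case $j=0$ allows us to interchange $\int f$ and $\Ex_\xi f(\xi/q)$. The error terms from this lemma will always be negligible, since $\mu^{-1},\nu^{-1},P=q^{o(1)}$.

\subsection{The unweighted mean square}
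\begin{lmm}\label{lmm:Dense}
For any fixed $A>0$ we have $\Ex_\xi|\Ex_pH(\xi\bar p)-H_0|^2\ll_A\nu^2L^{-A}$.
\end{lmm}
\begin{proof}
By Parseval's identity the left hand side is
\[\sum_{\chi\ne\chi_0}|\hat H(\chi)|^2|\Ex_p\chi(p)|^2.\]
Let $\Xc$ be the set of non-principal $\chi$ with $|\Ex_{v\in\Vc_r}\chi(v)|>V_r^{-\delta}$. By Lemma \ref{lmm:LargeValues}(i) we have $\#\Xc\le q^{3\delta}$.

Each $t\in\Tc$ factors as $t=v_rt'$, and $v_r$ and $p$ are coprime to every rough number. Therefore $\Ex_pH(\xi\bar p)=\Ex_{v_r\in\Vc_r}H'(\xi\bar v_r)$, where
\[H'(\xi)=\frac{\#\Vc_r}{\#\Pc}\sum_{\substack{n,t',p:\ \gcd(n,pt')=1\\ n\equiv Da'\bar\xi pt'\Mod q}}\beta_n.\]
The vectors $(n,pt')$ in this sum lie on distinct lines through $0$. They belong to a lattice of determinant $q$ and to a box of area $\lesssim q\nu P/V_r$. Since $\nu P\ge V_r$, Lemma \ref{lmm:Lines} gives $|H'|\lesssim\nu$. Hence the characters outside $\Xc$ contribute $\lesssim\nu^2E^{-2\delta}$, which is acceptable.

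For $\chi\in\Xc$ we drop the coprimality condition in $H$. Since $1\notin I$, \eqref{eq:GoodChars} gives
\[\hat H(\chi)\ll\frac{\nu}{N}\exp(-(\log L)^2)\Bigl|\sum_n\beta_n\chi(n)\Bigr|+\nu LX^{-\eta}.\]
We have $N\ge q^{1/2+\epsilon}$. By Lemma \ref{lmm:LargeValues}(ii), these characters therefore contribute $O(\nu^2\exp(-(\log L)^2))$.
\end{proof}

\subsection{Cauchy--Schwarz}
Let $h=\lfloor d_0/2\rfloor$. Let $\Lc$ and $\Lc'$ be the sets of divisors of $\Pi_0$ with $h$ and $h-\omega$ prime factors respectively. For $\ell\in\Lc$ put
\[H_\ell(\xi)=\Ex_{e\in\Ec,\,e|\ell}\,\Ex_pH(\xi\overline{ep}).\]
\begin{prpstn}[Removing the weight]\label{prpstn:Quadratic}
We have
\[\Ex_{\ell\in\Lc}\Ex_\xi\Psi(\xi)|H_\ell(\xi)-H_0|^2\ll\mu\nu^2/K.\]
\end{prpstn}
\begin{proof}[Proof of Proposition \ref{prpstn:TypeII} assuming Proposition \ref{prpstn:Quadratic}]
Every $e\in\Ec$ divides the same number of $\ell\in\Lc$, so the average in \eqref{eq:TypeIIForm} is $\Ex_\ell\Ex_\xi F(H_\ell-H_0)$. By Lemma \ref{lmm:Majorant} and Cauchy--Schwarz, the square of its absolute value is at most
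\[\mu_0\Ex_\ell\Ex_\xi Y|H_\ell-H_0|^2=\mu_0^2\Ex_\ell\Ex_\xi|H_\ell-H_0|^2+\mu_0\Ex_\ell\Ex_\xi\Psi|H_\ell-H_0|^2.\]
The function $H_\ell-H_0$ is an average of dilates of the function in Lemma \ref{lmm:Dense}. Thus both terms are $O_A(\mu^2\nu^2L^{-2A})$.
\end{proof}
The rest of the paper is devoted to Proposition \ref{prpstn:Quadratic}.

\section{Type II Estimate: The matrix bound}
\subsection{Quasirandomness of \texorpdfstring{$Y$}{Y}}
For $\theta\in\Rr/\Zz$ let $\Cb_\theta$ be the symmetric matrix $(\psi(pp'\theta))_{p,p'\in\Pc}$.
\begin{lmm}\label{lmm:Quasi}
We have
\[\Ex_\xi|\Ex_p\Psi(\xi p)|^2\ll P^{-2\delta},\qquad\Ex_\xi\|\Cb_{\xi/q}\|^4\ll(\#\Pc)^4P^{-2\delta}.\]
\end{lmm}
\begin{proof}
Let $G(\xi)=f(\xi/q)$, where $f$ is a step function bounded by $1$ with at most $q^{1/2-2\epsilon}$ discontinuities. The P\'olya--Vinogradov inequality gives $\hat G(\chi)\ll q^{-\epsilon}$ for $\chi\ne\chi_0$. By Lemma \ref{lmm:LargeValues}(i), we have $|\Ex_p\chi(p)|\le P^{-\delta}$ for all but $q^{3\delta}$ characters. Parseval's identity therefore gives
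\begin{equation}\label{eq:Averaging}
\Ex_\xi|\Ex_pG(\xi p)|^2=|\Ex_\xi G(\xi)|^2+O(P^{-2\delta}).
\end{equation}
Taking $G=\Psi$ proves the first bound.

Next take $G(\xi)=\Psi(\xi p_1)\Psi(\xi p_2)$, and average \eqref{eq:Averaging} over $p_1,p_2\in\Pc$. The left hand side becomes $(\#\Pc)^{-4}\Ex_\xi\tr\Cb_{\xi/q}^4$. The main term on the right becomes
\[\sum_{\chi,\chi'}|\hat\Psi(\chi)|^2|\hat\Psi(\chi')|^2|\Ex_p\chi\bar\chi'(p)|^2\ll P^{-2\delta}+q^{3\delta-2\epsilon},\]
since $\hat\Psi(\chi_0)=0$ and $\sum_\chi|\hat\Psi(\chi)|^2\le1$. This proves the second bound.
\end{proof}

We define a truncated matrix $\tilde\Cb_\theta$ as follows. If $\|\Cb_\theta\|>\#\Pc P^{-\delta/4}$ then $\tilde\Cb_\theta=0$. Otherwise $\tilde\Cb_\theta$ is obtained from $\Cb_\theta$ by setting row $p$ and column $p$ to zero whenever $\Ex_{p'}\psi(pp'\theta)>\mu$. Since $|\psi|\le\psi+2\mu_0$, for all $\theta$ and $p$ we have
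\begin{equation}\label{eq:Truncated}
\|\tilde\Cb_\theta\|\le\#\Pc P^{-\delta/4},\qquad\sum_{p'}|\tilde\Cb_\theta(p,p')|\ll\mu\#\Pc.
\end{equation}
The matrix $\tilde\Cb_\theta$ is determined by $\Cb_\theta$, so as a function of $\theta$ it has at most $q^{1/2-3\epsilon+o(1)}$ discontinuities. By Lemma \ref{lmm:Quasi} and Markov's inequality, for any given $p,p'$,
\begin{equation}\label{eq:RareChange}
\Ex_\xi|\Cb_{\xi/q}(p,p')-\tilde\Cb_{\xi/q}(p,p')|\ll P^{-\delta}+\mu^{-2}P^{-2\delta}\ll P^{-\delta}.
\end{equation}

\subsection{A random model for \texorpdfstring{$Z$}{Z}}
Let $\Pi$ be the product of the primes in $\Pc$, and let $\vartheta$ be uniformly distributed on $\Rr/\Zz$. For $g|\Pi_0$ put
\[\zeta(g,p)=z\Bigl(\frac{\Pi_0\Pi}{gp}\vartheta\Bigr).\]
By Lemma \ref{lmm:Transfer}, these random variables model the values $Z(\xi gp)$, provided that not too many primes $p$ are involved at once.

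\begin{lmm}\label{lmm:Independent}
Condition on the value of $\Pi\vartheta\Mod1$. Then the families $(\zeta(g,p))_{g|\Pi_0}$ for $p\in\Pc$ are mutually independent, and each $\zeta(g,p)$ equals $1$ with probability $\lesssim\nu$.
\end{lmm}
\begin{proof}
Write $\vartheta=(\vartheta'+j)/\Pi$, with $\vartheta'\in[0,1)$ fixed and $j$ uniform modulo $\Pi$. Then $\zeta(g,p)$ depends only on $j\Mod p$, so independence follows from the Chinese Remainder Theorem.

If $\zeta(g,p)=1$ then $z_0((\vartheta''+j')/p)=1$, where $\vartheta''=D\Pi_0\vartheta'/g$ is fixed and $j'=D\Pi_0j/g$ is uniform modulo $p$. In that case there are $t\in\Tc$ and $u\in\Zz$ with
\[|t\vartheta''-u|\le4PN/q,\qquad u\equiv-tj'\Mod p.\]
The points $(t,u)$ lie in a symmetric convex body of area $\lesssim\nu P$. By Lemma \ref{lmm:Lines} and \eqref{eq:Densities}, the ratio $u/t$ takes $\lesssim\nu P$ values. As $p\nmid t$, this ratio determines $j'\Mod p$.
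\end{proof}

\subsection{The norm estimate}
Each $\ell\in\Lc$ has $J_0=\binom h\omega$ divisors in $\Lc'$, and each $g\in\Lc'$ has $J_1=\binom{d_0-h+\omega}{\omega}$ multiples in $\Lc$. Both $J_0$ and $J_1$ are $\approx(d_0/\omega)^\omega$, and both are at most $E$. Put $\Delta=\mu\nu J_0^2\#\Pc$. Since $d_0\gg R/\log R$, \eqref{eq:Densities} gives
\begin{equation}\label{eq:Gain}
\Delta\approx\frac{J_0^2}{E}\approx\Bigl(\frac{d_0^2}{\omega^2R}\Bigr)^\omega\ge\omega^{\gamma\omega/2}.
\end{equation}
Thus $\Delta$ exceeds every fixed power of $K$. This is the source of our saving.

Fix a partition $\Pc=\Pc_1\sqcup\Pc_2$. Let $\Mb_\theta$ be the matrix with rows indexed by $\Lc'\times\Pc_1$, columns indexed by $\Lc'\times\Pc_2$, and entries
\[\Mb_\theta\bigl((g,p),(g',p')\bigr)=\sum_{\substack{\ell\in\Lc\\ g|\ell,\ g'|\ell}}\tilde\Cb_{\ell\theta}(p,p').\]
Let $\Bb_\xi$ be the submatrix of $\Mb_{\xi/q}$ formed by the rows and columns $(g,p)$ with $Z(\xi gp)=1$. Put $n_0=\#\Lc'\#\Pc$ and $k=\lceil\omega^{1+\gamma}\rceil$. Since $\log n_0\ll R$ and $\omega^{2+2\gamma}=o(L)$, we have
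\begin{equation}\label{eq:Moment}
n_0^{1/k}\lesssim1,\qquad P^{1/k}\ll1,\qquad n_0P^k=q^{o(1)}.
\end{equation}

\begin{lmm}[Norm of the sampled matrix]\label{lmm:Norm}
We have
\[\bigl(\Ex_\xi\|\Bb_\xi\|^{2k}\bigr)^{1/2k}\lesssim\Delta P^{-\delta/5}+\Delta^{1/2}.\]
\end{lmm}
\begin{proof}
We first treat the model. Let $\theta$ be uniform on $\Rr/\Zz$ and independent of $\vartheta$. Let $\Bb$ be the submatrix of $\Mb_\theta$ formed by the rows and columns with $\zeta(g,p)=1$. We condition on $\theta$ and $\Pi\vartheta$, and check the hypotheses of Lemma \ref{lmm:Sampling} for $\Mb_\theta/2$.

The incidence matrix of divisibility between $\Lc'$ and $\Lc$ has norm at most $(J_0J_1)^{1/2}$. By \eqref{eq:Truncated} we therefore have $\|\Mb_\theta\|\le J_0J_1\#\Pc P^{-\delta/4}$, and the rows and columns of $\Mb_\theta$ have $\ell^1$ norm $O(\mu J_0J_1\#\Pc)$.

The ratio of two distinct multiples $\ell\in\Lc$ of $g$ lies in $\Rc$. By \eqref{eq:Separation}, at most one of these multiples has $y(\ell pp'\theta)=1$. Thus the entries of $\Mb_\theta$ are bounded by $1+\mu_0J_1\le2$.

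We form blocks according to the value of $p$. If distinct rows $(g_1,p)$ and $(g_2,p)$ are both non-zero in some column $(g',p')$, then $g_1/g'$ and $g_2/g'$ are ratios of two elements of $\Ec$. Hence $g_1/g_2\in\Rc$, and by \eqref{eq:Separation} the two rows are not both selected. The same holds for columns. The remaining hypotheses are given by Lemma \ref{lmm:Independent}.

Lemma \ref{lmm:Sampling} with $t=L^2$ now gives $\|\Bb\|\le\lambda$ outside an event of probability $3n_02^{-L^2}$, for some constant $\lambda$ with
\[1\le\lambda\lesssim\mu^{-1}\Delta P^{-\delta/4}+\Delta^{1/2}\ll\Delta P^{-\delta/5}+\Delta^{1/2}.\]
We always have $\|\Bb\|\le2n_0$, and $k\log n_0=o(L^2)$. Thus the expectation of $\tr(\Bb\Bb^*)^k$ is at most $n_0\lambda^{2k}+1$.

It remains to compare this expectation with $\Ex_\xi\tr(\Bb_\xi\Bb_\xi^*)^k$. Expanding the trace and the entries of $\Mb_{\xi/q}$, we obtain at most $n_0(J_0J_1\#\Pc)^{2k}=q^{o(1)}$ terms of the form
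\[\Ex_\xi\prod_{i=1}^{2k}\tilde\Cb_{\ell_i\xi/q}(p_i,p_{i+1})\prod_{i=1}^{2k}Z(\xi g_ip_i),\]
where $p_{2k+1}=p_1$. The first product is a step function of $\xi/q$, bounded by $1$, with at most $q^{1/2-3\epsilon+o(1)}$ discontinuities. We apply Lemma \ref{lmm:Transfer} with $W=\Pi_0\operatorname{lcm}(p_1,\dots,p_{2k})$, which divides $\Pi_0\Pi$ and is $q^{o(1)}$ by \eqref{eq:Moment}. It shows that each term is within $O(q^{-\epsilon/3})$ of the corresponding term for $\Bb$. Hence
\[\Ex_\xi\|\Bb_\xi\|^{2k}\le\Ex_\xi\tr(\Bb_\xi\Bb_\xi^*)^k\le n_0\lambda^{2k}+2,\]
and the result follows from \eqref{eq:Moment}.
\end{proof}

\subsection{Proof of Proposition \ref{prpstn:Quadratic}}
Since $\Psi$ has mean zero,
\[\Ex_\xi\Psi|H_\ell-H_0|^2=\Ex_\xi\Psi|H_\ell|^2+O\bigl(\nu|\Ex_\xi\Psi H_\ell|\bigr).\]
By Lemmas \ref{lmm:Transfer} and \ref{lmm:Quasi},
\[|\Ex_\xi\Psi H_\ell|\le\max_{e\in\Ec}\Ex_\xi Z(\xi)|\Ex_p\Psi(\xi ep)|\ll\nu P^{-\delta}.\]
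The error term is therefore acceptable.

We expand $|H_\ell(\xi)|^2$ as an average of $H(\xi\overline{ep'})\overline{H(\xi\overline{e'p})}$ over $e,e'|\ell$ and $p,p'\in\Pc$. By Lemma \ref{lmm:Transfer} and \eqref{eq:Densities}, the terms with $p=p'$ contribute at most
\[\frac{1}{\#\Pc}\max_{e,p}\Ex_\xi|\Psi(\xi ep)|Z(\xi)\ll\frac{\mu\nu}{\#\Pc}\lesssim\frac{\mu\nu^2}{E^4}.\]
In the other terms we replace $\xi$ by $\xi\ell pp'$, and put $g=\ell/e$ and $g'=\ell/e'$. After averaging over $\ell$, their contribution is
\begin{equation}\label{eq:OffDiagonal}
\frac{1}{\#\Lc\,J_0^2(\#\Pc)^2}\Ex_\xi\sum_{p\ne p'}\sum_{g,g'\in\Lc'}H(\xi gp)\overline{H(\xi g'p')}\sum_{\substack{\ell\in\Lc\\ g|\ell,\ g'|\ell}}\Cb_{\ell\xi/q}(p,p').
\end{equation}

We now replace $\Cb$ by $\tilde\Cb$. For $p\ne p'$, Lemma \ref{lmm:Transfer}, Lemma \ref{lmm:Independent} and \eqref{eq:RareChange} give
\[\Ex_\xi|\Cb_{\ell\xi/q}(p,p')-\tilde\Cb_{\ell\xi/q}(p,p')|Z(\xi gp)Z(\xi g'p')\lesssim\nu^2P^{-\delta},\]
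so this changes \eqref{eq:OffDiagonal} by an acceptable amount.

A pair $p\ne p'$ lies in $\Pc_1\times\Pc_2$ for exactly a quarter of the partitions $\Pc=\Pc_1\sqcup\Pc_2$. At the cost of a factor $4$, we may therefore restrict to $p\in\Pc_1$ and $p'\in\Pc_2$ for one partition, independent of $\xi$. Since $|H|\le Z$, the expression inside $\Ex_\xi$ is then bounded by $\|\Bb_\xi\|S_\xi$, where
\[S_\xi=\sum_{g\in\Lc'}\sum_{p\in\Pc}Z(\xi gp).\]
We have $S_\xi\le n_0$ and $\Ex_\xi S_\xi\ll\nu n_0$. Since $\nu\ge1/P$, H\"older's inequality, \eqref{eq:Moment} and Lemma \ref{lmm:Norm} give
\[\Ex_\xi\|\Bb_\xi\|S_\xi\ll n_0\nu^{1-1/2k}\bigl(\Ex_\xi\|\Bb_\xi\|^{2k}\bigr)^{1/2k}\lesssim n_0\nu\bigl(\Delta P^{-\delta/5}+\Delta^{1/2}\bigr).\]
Finally, $\#\Lc'\le\#\Lc$ because $h\le d_0/2$. The remaining contribution to \eqref{eq:OffDiagonal} is thus
\[\lesssim\frac{\nu}{J_0^2\#\Pc}\bigl(\Delta P^{-\delta/5}+\Delta^{1/2}\bigr)=\mu\nu^2\bigl(P^{-\delta/5}+\Delta^{-1/2}\bigr).\]
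By \eqref{eq:Gain}, this contribution is $O(\mu\nu^2/K)$. \qed

This gives Proposition \ref{prpstn:TypeII}, and hence Theorems \ref{thrm:Approx}, \ref{thrm:Palindrome} and \ref{thrm:Main}.

\end{document}
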